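\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage[left=1.9cm,right=1.9cm,top=2cm,bottom=2.5cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Br}{\mathrm{Bar}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\len}{\operatorname{length}}
\newcommand{\ev}{\mathrm{ev}}

\begin{document}
\title[Morava $K$-theory of iterated loop spaces of spheres]{Koszul duality and the Morava $K$-theory of iterated loop spaces of spheres}
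\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Starting from the pairing which underlies the Koszul self duality of $E_n$, we compute the ranks of the height two Morava $K$-theory of every Snaith summand of $\Omega^nS^m$, and of every unordered configuration space of $\mathbb{R}^n$, at all odd primes. At any height $h\leq 2p-2$, we reduce the same calculation to finite complexes built from isogenies of the Lubin--Tate formal group.
\end{abstract}
\maketitle

\section{Introduction}

The Koszul self duality of the little disks operad in spectra was proven by Ching--Salvatore \cite{CS}, and Malin later obtained it from a Pontryagin--Thom construction on one point compactified configuration spaces \cite{Malin}. Much of the interest of this duality lies in its promise for algebras: it should let us calculate with $E_n$-algebras over the sphere spectrum, as we already can over $\mathbb{Q}$. The first test is the free $E_n$-algebra on a sphere, whose summand of weight $w$ is
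\[D_{n,w}(S^q):=E_n(w)_+\wedge_{\Sigma_w}(S^q)^{\wedge w}.\]
For $q\geq1$ the wedge of these spectra is $\Sigma^\infty_+\Omega^nS^{n+q}$ \cite{Snaith}, and for $q=0$ they are the suspension spectra of the unordered configuration spaces of $\mathbb{R}^n$.

Cohen computed their ordinary homology in 1976 \cite{Cohen}. Their Morava $K$-theory has been much more resistant. It is the subject of a program of Ravenel from 1998 \cite{Ravenel}, and it is one of the open problems with which Knudsen ends his survey of configuration spaces and self duality \cite{KnudsenSurvey}. To our knowledge, complete answers have been available only at height one and for a small number of loops.

In this paper, we give the ranks at height two for every number of loops. Fix an odd prime $p$ and a height $h$, and let $K_*$ be Morava $K$-theory of height $h$, graded by parity. For $n+q$ odd, the series
\[P_n(z):=\sum_{w\geq0}\big(\dim K_0D_{n,w}(S^q)+\varepsilon\dim K_1D_{n,w}(S^q)\big)z^w,\qquad \varepsilon^2=1,\]
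does not depend on $q$. For $n+q$ even, the corresponding series is $P_{n-1}(z)P_n(z^2)$ (Proposition \ref{prp:even}), so it is enough to find $P_n$. Put $Q_n(z)=(1-z)^{-1}$ for $n$ odd and $Q_n(z)=1+\varepsilon z$ for $n$ even. Put
\begin{equation}\label{eq:Phi}
\nu_r:=\frac{p^{r+1}+p^r-2}{p-1}\quad(r\geq0),\qquad \nu_r:=0\quad(r<0),\qquad \Phi^c_r(k):=\sum_{b=0}^{k}\min(k-b,\;c\,\nu_{r-2b}).
\end{equation}

\begin{thm}[Theorem \ref{thm:two}: Height two]
Let $p$ be odd, $h=2$ and $n\geq1$. Then
\[P_n(z)=Q_n(z)\prod_{r=1}^{n}\left(\frac{1+\varepsilon z^{p^r}}{1-z^{p^r}}\right)^{\lambda_r-\lambda_{r-1}},\qquad\text{where}\quad \lambda_r=\Phi^1_r\big(\lfloor \tfrac n2\rfloor+1\big)+\Phi^p_{r-2}\big(\lfloor\tfrac{n-1}2\rfloor\big).\]
\end{thm}

For $n=2,3,4,5,6$ the nonzero exponents are $(1,1)$, $(1,2)$, $(2,2,1,1)$, $(2,3,1,2)$ and $(3,3,2,2,1,1)$, at every odd prime. For large $n$ they depend on $p$.

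This is a special case of a theorem for general heights. In Definition \ref{dfn:complex} we write down cochain complexes $\cC_r(N)$, concentrated in degrees $0,\dots,h$, of finite length modules over the Lubin--Tate ring. They depend only on the Lubin--Tate formal group and its isogenies.

\begin{thm}[Theorem \ref{thm:general}: General height]
Let $p$ be odd, $h\leq 2p-2$ and $n\geq3$. Then
\[P_n(z)=Q_n(z)\prod_{r\geq1}\left(\frac{1+\varepsilon z^{p^r}}{1-z^{p^r}}\right)^{d_r-d_{r-1}},\qquad\text{where}\quad d_r=\sum_{j\equiv n+1\ (2)}\len H^j\Big(\cC_r\big(\tfrac{n+j-1}{2}\big)\Big).\]
\end{thm}

Duality converts the free $E_n$-algebra into an iterated bar construction on a polynomial ring. The Morava $K$-theory of an iterated bar construction is a Hopf algebra, and its Dieudonn\'e module takes cofiber sequences of commutative algebras to long exact sequences. This makes the problem linear, and a cofreeness theorem of Burklund--Schlank--Yuan identifies the coefficients. At height two, the resulting linear algebra is governed by the intersections of an explicit family of curves on an arithmetic surface.

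Parts of the problem remain open. We do not treat $p=2$, heights above $2p-2$, Morava $E$-theory, or the finer grading modulo $2(p^h-1)$. For $h\geq3$ we have no closed formula for the cohomology of $\cC_r(N)$.

\section{Related work}

Yamaguchi computed the Morava $K$-theory of $\Omega^2S^{2m+1}$ at all heights \cite{Yamaguchi}, and Tamaki studied triple loop spaces \cite{Tamaki}. Height one is due to Langsetmo \cite{Langsetmo}. Building on Knudsen's higher enveloping algebras \cite{KnudsenHEA}, Brantner--Hahn--Knudsen constructed a spectral sequence for the Morava $E$-theory of labeled configuration spaces and completed the calculation in weight $p$ \cite{BHK}. Our results concern all weights at once.

The idea that Dieudonn\'e modules turn the homology of infinite loop spaces into a homology theory is explained by Goerss \cite{Goerss}. The exactness argument of Section \ref{section:dieudonne} adapts those of Moore--Smith \cite{MS} and Bousfield \cite{Bousfield} from fibrations of spaces to cofiber sequences of algebras.

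We rely on the theory of power operations due to Strickland, Ando--Hopkins--Strickland and Rezk \cite{Strickland,AHS,RezkCong,RezkKoszul}, and on \cite{BSY}. Koszul complexes similar to $\cC_r(N)$, with other coefficients, compute the $E$-theory of the Bousfield--Kuhn functor on odd spheres \cite{BR}. Their shape at height two is due to Rezk \cite{RezkMod} and was used by Zhu \cite{Zhu}. The curves in Section \ref{section:isogenies} are modeled on the quasi-canonical lifts of Gross \cite{Gross} and the special divisors of Kudla--Rapoport \cite{KR}, though we use no results from those papers.

\section{Outline and conventions}

In Section \ref{section:duality}, we pass from free $E_n$-algebras to bar constructions. In Section \ref{section:dieudonne}, we prove exactness of Dieudonn\'e modules. In Section \ref{section:power}, we recall power operations and define $\cC_r(N)$. In Section \ref{section:general}, we prove the theorem for general heights. Sections \ref{section:isogenies} and \ref{section:two} carry out the calculation at height two. They consist of commutative algebra and can be read directly after Definition \ref{dfn:complex}.

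Throughout, $p$ is odd and $K_*X:=K(h)_*X\otimes_{K(h)_*}\Fp$, where $v_h\mapsto1$. This is a symmetric monoidal functor to $\mathbb{Z}/2$-graded vector spaces.

By an \emph{algebra} we mean an $E_\infty$-algebra $R$ in $\mathbb{N}$-graded spectra with $R(0)=\bS$ and with each $K_*R(w)$ finite dimensional. We call this grading the \emph{weight}. Algebras form a pointed $\infty$-category. The cofiber of $R\to R'$ is $R'\wedge_R\bS$, and the suspension of $R$ is the bar construction $\Br R$. We write $\bP X$ for the free algebra on a spectrum $X$ graded by positive weights, so that $\Br\,\bP X=\bP\Sigma X$. The monoid algebra $\bS[\mathbb{N}]$ has its generator in weight one.

\section{Koszul duality for free \texorpdfstring{$E_n$}{En}-algebras}\label{section:duality}

We use the self duality of $E_n$ only one arity at a time, where it says that the Pontryagin--Thom pairing
\begin{equation}\label{eq:pairing}
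E_n(w)_+\wedge\mathrm{Conf}(\mathbb{R}^n,w)^+\to(S^n)^{\wedge w}
\end{equation}
is a $\Sigma_w$-equivariant duality pairing \cite[Section 8]{Malin}.

\begin{prp}\label{prp:duality}
If $n+q$ is odd, then $K_*D_{n,w}(S^q)$ is isomorphic to the dual of $K_*(\Br^{n+1}\bS[\mathbb{N}])(w)$.
\end{prp}

\begin{proof}
The integral homology of $\Br\,\bS[\mathbb{N}]$ is $\Tor^{\mathbb{Z}[\mathbb{N}]}(\mathbb{Z},\mathbb{Z})$. Hence this algebra is concentrated in weights $0$ and $1$, and it is the trivial algebra $\bS\vee S^1$. Applying $\Br^n$ amounts to tensoring with the pointed space $S^n$. The tensor of a pointed finite complex $Y$ with $\bS\vee S^1$ is given in weight $w$ by
\[\big((Y^{\wedge w}/\text{fat diagonal})\wedge(S^1)^{\wedge w}\big)_{h\Sigma_w},\]
as one checks for finite pointed sets and then realizes; compare \cite{Kuhn,AF}. For $Y=S^n$, the first factor is $\mathrm{Conf}(\mathbb{R}^n,w)^+$. Since $\Sigma_w$ acts freely on the homotopy finite space $E_n(w)$, the pairing \eqref{eq:pairing} identifies the Spanier--Whitehead dual of the result with $D_{n,w}(S^{-n-1})$.

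The spectra $D_{n,w}(S^{-n-1})$ and $D_{n,w}(S^q)$ are Thom spectra of virtual bundles which differ by an even multiple of the permutation bundle. The difference is complex, so the Thom isomorphism finishes the proof.
\end{proof}

\begin{prp}\label{prp:even}
If $n\geq2$ and $n+q$ is even, the Poincar\'e series of $\bigoplus_wK_*D_{n,w}(S^q)$ is $P_{n-1}(z)P_n(z^2)$.
\end{prp}

\begin{proof}
This is Serre's splitting, with weights. The bracket of the generator with itself induces a map of free $E_n$-algebras $\bigvee_wD_{n,w}(S^{2q+n-1})\to\bigvee_wD_{n,w}(S^q)$ which doubles weights. Its product with the inclusion of $\bigvee_wD_{n-1,w}(S^q)$ is a mod $p$ homology isomorphism by Cohen's calculation \cite{Cohen}. Each weight is a finite spectrum, so it is a $K_*$-isomorphism.
\end{proof}

\section{Dieudonn\'e modules of iterated bar constructions}\label{section:dieudonne}

By a \emph{Hopf algebra} we mean a bicommutative Hopf algebra over $\Fp$, graded by parity and by weight, which is connected and of finite type for the weight. For $m\geq2$, the pinch map makes $K_*\Br^mR$ a Hopf algebra.

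We recall the structure theory from \cite{Schoeller,Goerss}. Since $p$ is odd, a Hopf algebra $H$ is naturally the tensor product of an even Hopf algebra $H^\ev$ and the exterior algebra on its odd primitives. For $w=vp^r$ with $p\nmid v$, let $\Fp[x_0,\dots,x_r]$ be the Hopf algebra of functions on Witt vectors of length $r+1$, with $x_a$ of weight $vp^a$.

\begin{dfn}
The Dieudonn\'e module $D_w(H)$ is the group of maps of Hopf algebras $\Fp[x_0,\dots,x_r]\to H^\ev$.
\end{dfn}

The functors $D_w$ are exact and take values in finite $p$-groups. They are related by operators $F:D_w\to D_{pw}$ and $V:D_{pw}\to D_w$. Evaluation on $x_r$ identifies the cokernel of $F$ in $D_w(H)$ with the weight $w$ indecomposables of $H^\ev$. If $H^\ev$ is polynomial then $F$ is injective, and if its dual is polynomial then $V$ is surjective.

\begin{lem}\label{lem:series}
Let $\ell(w)$ be the length of $D_w(K_*\Br^{n+1}\bS[\mathbb{N}])$, with $\ell(w/p):=0$ if $p\nmid w$. Then
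\[P_n(z)=Q_n(z)\prod_{w\geq2}\left(\frac{1+\varepsilon z^w}{1-z^w}\right)^{\ell(w)-\ell(w/p)}.\]
\end{lem}

\begin{proof}
The simple even Hopf algebras are the $\Fp[x]/x^p$ with $x$ primitive of some weight $w$. Such a factor contributes $1$ to $\ell(w)$ and $(1-z^{pw})/(1-z^w)$ to the Poincar\'e series. If there are $o(w)$ odd primitives in weight $w$, Proposition \ref{prp:duality} gives
\[P_n(z)=\prod_{w\geq1}(1+\varepsilon z^w)^{o(w)}(1-z^w)^{\ell(w/p)-\ell(w)}.\]
The factor for $w=1$ is $Q_n(z)$, as the weight one part is $S^{n+1}$. Setting $\varepsilon=-1$ gives the series of Euler characteristics of finite spectra, which may be computed rationally. The rational homology of $\Br^{n+1}\bS[\mathbb{N}]$ is free graded commutative on one class of weight one. Hence the factors with $w\geq2$ multiply to $1$ when $\varepsilon=-1$, which forces $o(w)=\ell(w)-\ell(w/p)$.
\end{proof}

\begin{prp}[Exactness]\label{prp:exact}
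If $R\to R'\to R''$ is a cofiber sequence of algebras, then for every $w$ there is a long exact sequence
\[D_wK_*\Br^2R\to D_wK_*\Br^2R'\to D_wK_*\Br^2R''\to D_wK_*\Br^3R\to D_wK_*\Br^3R'\to\cdots.\]
\end{prp}

\begin{proof}
Any three consecutive terms come from applying $\Br^2$ to a cofiber sequence, so it suffices to treat the first three. Call the Hopf algebras $H\to H'\to H''$, and let $H_0$ and $C$ be the kernel and cokernel of $H\to H'$. We must show that $C^\ev\to H''$ is injective.

The bar spectral sequence is a spectral sequence of Hopf algebras, finite in each weight. A Hopf algebra is free over any Hopf subalgebra, so it starts from $\Tor^H(H',\Fp)\cong C\otimes\Tor^{H_0}(\Fp,\Fp)$. We work with its dual,
\[E_2=C^\vee\otimes\Ext_{H_0}(\Fp,\Fp)\Longrightarrow(H'')^\vee,\]
and show that $(C^\ev)^\vee$ consists of permanent cycles. By Borel's structure theorem for $H_0$, the second factor is free graded commutative on generators of filtration $1$ and $2$, and the odd generators have filtration $1$. Verschiebung divides filtration by $p\geq3$, so it vanishes on this factor, which is therefore primitively generated.

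We claim that every page has the form
\[E_\rho=(C^\ev)^\vee\otimes\Lambda(O_\rho)\otimes U_\rho,\]
where $O_\rho$ consists of odd primitives of filtration at most $1$, and $U_\rho$ is the quotient of the polynomial Hopf algebra $U_2$ by primitives of filtration at most $\rho$. This holds for $\rho=2$. Suppose that it holds for $\rho$.

There are no odd primitives of filtration at least $2$, so $d_\rho$ kills the primitive generators of $U_\rho$. It also kills $(C^\ev)^\vee$, since the first nonzero value in order of weight would be such a primitive. Thus $d_\rho$ is determined by a map from $O_\rho$ to the primitives of $U_\rho$, with image in filtrations $\rho$ and $\rho+1$.

The primitives of $U_\rho$ form a module over the polynomial ring generated by the $p$th power map, which multiplies filtration by $p$. This module is the quotient of a free module by elements of filtration at most $\rho$, so it has no torsion in filtration at least $\rho$. Hence the image of $d_\rho$ freely generates a polynomial Hopf subalgebra of $U_\rho$. Since $U_\rho$ is free over it, the homology of $d_\rho$ is obtained by dividing $U_\rho$ by this image and replacing $O_\rho$ by the kernel. This proves the claim, and shows that every differential vanishes on $(C^\ev)^\vee$.
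\end{proof}

\section{Power operations}\label{section:power}

Let $\mathbb{G}$ be the universal deformation of the Honda formal group of height $h$ over $\Fp$, and let $E$ be its Lubin--Tate spectrum. Write $A=\pi_0E=\mathbb{Z}_p[[u_1,\dots,u_{h-1}]]$, with maximal ideal $\fm$, and fix a generator $\beta$ of $\omega=\pi_2E$. We let $E_*$ denote completed homology, taken one weight at a time. A graded spectrum $X$ is \emph{even} if $E_*X$ is finite free on even generators in each weight, in which case $K_*X=E_0X/\fm$. We need the following results.

\begin{enumerate}
\item[(P1)] \cite{Strickland,RezkCong} If $X$ is even, then $\bP X$ is even and $E_0\bP X=\bT(E_0X)$ for a monad $\bT$, while $K_*\bP\Sigma X$ is exterior on odd generators. The Hopf algebra of operations $\bT(A)=\bigoplus_wE_0B\Sigma_w$ is polynomial on generators whose weights are powers of $p$, and its dual is also polynomial.

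\item[(P2)] \cite{Strickland,AHS} The quotient $A_a$ of $E^0B\Sigma_{p^a}$ by transfers classifies subgroups of $\mathbb{G}$ of order $p^a$. There are maps $s,t:A\to A_a$ classifying the source and target of the universal isogeny. Via $s$, the ring $A_a$ is free of rank the number of subgroups of order $p^a$ in $(\mathbb{Q}_p/\mathbb{Z}_p)^h$. The isogeny acts on cotangent lines by the Euler class $e_a\in A_a$, and the total power operation is $g\beta^i\mapsto t(g)e_a^i\beta^i$. We write $e=e_1$. The reduced cohomology $\tilde E^0B\Sigma_p$ maps isomorphically to $eA_1$.

\item[(P3)] \cite{RezkCong,RezkKoszul,BR} The indecomposables of $\bT(A)$ form a graded ring $\Delta=\bigoplus_a\Delta[a]$, with $\Delta[a]$ in weight $p^a$. The dual of $\Delta[a]$ is $e_aA_a\cong A_a$, and the product is dual to composition of isogenies. The indecomposables $Q$ of an augmented $\bT$-algebra form a $\Delta$-module, and $Q\bT(M)=\Delta\otimes_AM$. For $i\geq1$, the group $\omega^i=\tilde E^0S^{2i}$ is a $\Delta$-module, with structure maps $g\beta^i\mapsto t(g)e_a^{i-1}\beta^i$ under these identifications.

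\item[(P4)] \cite{RezkKoszul} Let $C^j$ be the quotient of the $j$-fold tensor product $A_1\,{}_s\!\otimes_t\cdots{}_s\!\otimes_tA_1$ by the images of $A_2$ in all pairs of adjacent factors, with $C^0=A$. Regard it as an $A$-module via $s$ on the last factor. It is free of rank $p^{\binom j2}\binom hj_p$, and zero for $j>h$. The ring $\Delta$ is Koszul: the Koszul complex $\Delta\otimes_A(C^\bullet)^\vee$ resolves the trivial module $A$.

\item[(P5)] \cite[Section 3]{BSY} The $\bT$-algebra $A$ is cofree on $\Fp$. That is, the map $A\to\Hom_{A\text{-alg}}(\bT(A),\Fp)$ which sends $g$ to $\theta\mapsto\theta(g)\bmod\fm$ is a bijection.
\end{enumerate}

From now on, we regard $A$ as a subring of $A_1$ via $s$.

\begin{dfn}
For $r\geq0$, let $I_r$ be the set of $g\in A$ such that $\theta(g)\in\fm$ for every operation $\theta$ of positive weight at most $p^r$. For $r<0$, let $I_r=A$. Put $\ell_r=\len A/I_r$.
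\end{dfn}

\begin{lem}\label{lem:ideals}
The set $I_r$ is an ideal, and $\ell_r=\sum_{a=0}^r\operatorname{rank}A_a$. We have $I_0=\fm$, and for $r\geq1$
\[I_r=\{g\in I_{r-1}\;:\;t(g)-g^p\in eI_{r-1}A_1\}.\]
\end{lem}

\begin{proof}
The bijection (P5) is additive for the group structure given by the coproduct. Under it, $I_r$ is the kernel of restriction to the Hopf subalgebra generated in weights at most $p^r$. This is an ideal because scalars act on $\bT(A)$ by graded endomorphisms. Its index is as stated because $\bT(A)$ is polynomial, with $\operatorname{rank}A_a$ generators in weight $p^a$.

The subgroup $\Sigma_p\wr\Sigma_{p^{a-1}}\subset\Sigma_{p^a}$ has index prime to $p$. Hence every operation of weight $p^a$ is a polynomial in operations of weight at most $p^{a-1}$ applied to operations of weight $p$. It follows that $g\in I_r$ if and only if $g\in I_{r-1}$ and every operation of weight $p$ carries $g$ into $I_{r-1}$. The total operation of weight $p$ is the sum of $g^p$ and the element $t(g)-g^p$ of $\tilde E^0B\Sigma_p=eA_1$, which gives the formula.
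\end{proof}

In particular $t(I_r)\subset I_{r-1}A_1$, so the following makes sense.

\begin{dfn}\label{dfn:complex}
For $r,N\geq0$, the complex $\cC_r(N)$ is
\[A/I_r\to C^1\otimes_AA/I_{r-1}\to\dots\to C^h\otimes_AA/I_{r-h},\]
where the differential sends $c\otimes g$ to the class of $(c\otimes e^Nt(g))\otimes1$.
\end{dfn}

We now compute the Dieudonn\'e modules of free algebras. For $i\geq1$ and $w=vp^r$ with $p\nmid v$, let $W(i,w)$ be the graded module given by $\omega^i/I_{r-j}\omega^i$ in weight $vp^j$ for $j\geq0$, and by zero in other weights. It inherits a $\Delta$-action from $\omega^i$, since by (P3) and Lemma \ref{lem:ideals} the generators $\Delta[1]$ carry $I_a\omega^i$ into $I_{a-1}\omega^i$.

\begin{prp}\label{prp:free}
Let $R=\bP X$ with $X$ even, and let $i\geq1$. Then $D_wK_*\Br^{2i+1}R=0$, and there is an isomorphism
\[\Hom(D_wK_*\Br^{2i}R,\mathbb{Q}/\mathbb{Z})\cong\Hom_\Delta(QE_0R,W(i,w)),\]
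where the maps on the right preserve weight. Both sides are quotients of $\pi_{2i}\mathrm{Map}_{E_\infty}(R,E)$, compatibly with this isomorphism and with all maps between such free algebras.
\end{prp}

\begin{proof}
The vanishing follows from (P1). Let $H=K_*\Br^{2i}R=K_*\bP\Sigma^{2i}X$. Forgetting the grading on $R$, and taking the augmentation as basepoint, put
\[G:=\pi_{2i}\mathrm{Map}_{E_\infty}(R,E)=\pi_0\mathrm{Map}_{E_\infty}(\Br^{2i}R,E)=\Hom_A(E_0X,\omega^i).\]
There are two natural maps out of $G$. First, $G$ is the group of ungraded $\Delta$-module maps $QE_0R\to\omega^i$, so it surjects onto $\Hom_\Delta(QE_0R,W(i,w))$. Second, an element of $G$ induces a ring map $H\to\Fp$. Composing it with an element of $D_w(H)$ gives a Witt vector of length $r+1$ over $\Fp$, so we obtain a homomorphism
\[G\to\Hom(D_w(H),\mathbb{Z}/p^{r+1}).\]
It suffices to show that this map is surjective with the same kernel as the first.

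A basis of $E_0X$ decomposes $H$ as a tensor product, so we may assume there is one basis element. Both targets vanish unless its weight is $vp^j$ with $j\leq r$. In that case $H$ is $\bT(A)/\fm$ with its weights multiplied by $vp^j$, and the first map has kernel $I_{r-j}\omega^i$.

By (P1), the operator $V$ is surjective. Hence the images of the elements of $D_w(H)$ generate the subalgebra of $H$ generated in weights at most $w$, and the second map also has kernel $I_{r-j}\omega^i$. By (P1) again, $F$ is injective, so $D_w(H)$ has length $\sum_{a\leq r-j}\operatorname{rank}A_a$. This is $\ell_{r-j}$ by Lemma \ref{lem:ideals}, so the second map is surjective.
\end{proof}

\section{The calculation at general height}\label{section:general}

\begin{thm}[General height]\label{thm:general}
Let $p$ be odd, $h\leq2p-2$ and $n\geq3$. Then $D_w(K_*\Br^{n+1}\bS[\mathbb{N}])$ vanishes unless $w$ is a power of $p$, and for $w=p^r$ it has length
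\[d_r=\sum_{j\equiv n+1\ (2)}\len H^j\Big(\cC_r\big(\tfrac{n+j-1}2\big)\Big).\]
Consequently
\[P_n(z)=Q_n(z)\prod_{r\geq1}\left(\frac{1+\varepsilon z^{p^r}}{1-z^{p^r}}\right)^{d_r-d_{r-1}}.\]
\end{thm}

\begin{proof}
The last statement follows from the first by Lemma \ref{lem:series}.

\emph{The spectral sequence.} Put $R=\bS[\mathbb{N}]$. Let $\bar R$ be its part of positive weight, and let $\bar\bP$ be the free nonunital algebra monad. Then $R$ is the realization of the simplicial algebra $R_j=\bP\bar\bP^j\bar R$. The spectra $\bar\bP^j\bar R$ are even by (P1). The degeneracies are induced by inclusions of wedge summands, and we let $X_j\subset\bar\bP^j\bar R$ be the complement of the degenerate summands. The skeleta $R^{(j)}$ of the realization then fit into cofiber sequences of algebras
\[R^{(j-1)}\to R^{(j)}\to\Br^j\bP X_j.\]
This filtration is finite in each weight, since $X_j$ vanishes in weights at most $j$.

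Fix $w$. The long exact sequences of Proposition \ref{prp:exact} give a spectral sequence
\[E^1_{j,m}=D_wK_*\Br^{m+j}\bP X_j\Longrightarrow D_wK_*\Br^mR,\qquad\partial^\rho:E^\rho_{j,m}\to E^\rho_{j-\rho,m+1}.\]
Those sequences begin at $m=2$, so the $E^2$-page is defined, and the spectral sequence converges, for $m\geq3$. We are interested in $m=n+1\geq4$, so every differential that concerns us begins and ends in this range.

\emph{The second page.} By Proposition \ref{prp:free}, $E^1_{j,m}$ vanishes if $m+j$ is odd. If $m+j=2i$, its Pontryagin dual is a natural quotient of the term in degree $j$ of the normalized cochain complex of $\pi_{2i}\mathrm{Map}_{E_\infty}(R_\bullet,E)$. On that complex, the attaching maps of the skeleta induce the alternating sum of the cofaces. Hence the dual of $E^2_{j,m}$ is
\[H^j\Hom_\Delta(QE_0R_\bullet,W(i,w)).\]
Now $E_0R_\bullet$ is the monadic bar resolution of the polynomial ring $E_0R=A[\mathbb{N}]$, and it consists of polynomial $A$-algebras by (P1). Its indecomposables therefore compute the cotangent complex of $A[\mathbb{N}]$ at the augmentation, which is a copy of $A$ in weight one. By (P3), $QE_0R_\bullet$ is a resolution of this trivial module by free $\Delta$-modules. Thus the dual of $E^2_{j,m}$ is
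\[\Ext^j_\Delta(A,W(i,w)).\]
We compute this with the Koszul resolution (P4), whose generators in degree $j$ have weight $p^j$. It vanishes if $j>h$ or if $w$ is not a power of $p$. For $w=p^r$, the structure maps in (P3) show that it is $H^j(\cC_r(i-1))$.

\emph{Degeneration.} By parity, $\partial^\rho=0$ for even $\rho$. For odd $\rho$, it lowers $i$ by $(\rho-1)/2$. The central subgroup $\Fp^\times$ of the Morava stabilizer group acts on $E$ by $E_\infty$-maps and on $K_*$ by monoidal automorphisms, so it acts on the spectral sequence. An element $\zeta\in\Fp^\times\subset\mathbb{Z}_p^\times$ fixes $A$. It preserves every subgroup of $\mathbb{G}$ and commutes with every isogeny, so it fixes $\Delta$. It acts on $\omega$ by $\zeta$, and therefore on $\Ext^j_\Delta(A,W(i,w))$ by $\zeta^i$.

It follows that for $\rho\geq2$ the differential $\partial^\rho$ vanishes unless $\rho\equiv1$ modulo $2(p-1)$. In that case $\rho\geq2p-1>h$, and it vanishes because $E^2$ lies in filtrations $0\leq j\leq h$. So $E^2=E^\infty$. Adding up the lengths with $m=n+1$ and $i-1=(n+j-1)/2$ proves the theorem.
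\end{proof}

\begin{remark}
At height one, $A=A_1=\mathbb{Z}_p$ and $I_r=(p^{r+1})$. Up to a unit, $\cC_r(N)$ is the map $p^N:\mathbb{Z}/p^{r+1}\to\mathbb{Z}/p^r$. The exponent $d_r-d_{r-1}$ is therefore $1$ for $r\leq n/2$, and $0$ otherwise.
\end{remark}

\section{Isogenies at height two}\label{section:isogenies}

From now on $h=2$ and $A=\mathbb{Z}_p[[u]]$. The ring $A_1$ is free over $A$ with basis $1,e,\dots,e^p$, and $A_a$ has rank $[a+1]$, where $[a]:=1+p+\dots+p^{a-1}$.

On the Honda formal group, $[p]$ is the square of Frobenius. Passing to the dual isogeny therefore defines an involution $b\mapsto\bar b$ of $A_1$, with $\bar g=t(g)$ for $g\in A$. An isogeny and its dual compose to $[p]$, so
\[e\bar e=p.\]
The quotient $A_1/e$ classifies the Frobenius isogeny in characteristic $p$. Thus $A_1/e=\Fp[[u]]$, and in this ring $\bar g=g^p$, while $\bar e$ is the Hasse invariant, a uniformizer. It follows that $A_1$ is a regular local ring of dimension two with parameters $e,\bar e$, and in particular a unique factorization domain. Applying the involution, $A_1/\bar e=\Fp[[e]]$, and $u$ has order $p$ in this ring.

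\begin{lem}\label{lem:shape}
The complex $\cC_r(N)$ is isomorphic to
\[A/I_r\xrightarrow{\ g\mapsto e^N\bar g\ }A_1/I_{r-1}A_1\xrightarrow{\ b\mapsto e^N\bar b\ }A_1/(A+I_{r-2}A_1).\]
\end{lem}

\begin{proof}
The map $A_1\,{}_s\!\otimes_tA_1\to A_1$ sending $b\otimes b'$ to $\bar bb'$ classifies an isogeny followed by its dual. It is surjective. The composite isogeny has kernel $\mathbb{G}[p]$, which is defined over $A$, so the image of $A_2$ lands in $A$. We obtain a surjection $C^2\to A_1/A$ of free modules of rank $p$, which must be an isomorphism.
\end{proof}

Put $\delta_0=1$ and $\delta_a=(p+1)p^{a-1}$ for $a\geq1$. For $r\geq0$, the numbers $\nu_r$ of \eqref{eq:Phi} satisfy
\begin{equation}\label{eq:nu}
\nu_r=\delta_0+\dots+\delta_r=[r+1]+[r],\qquad\nu_{r+1}=p\nu_r+2,\qquad\delta_{r+1}=(p-1)\nu_r+2.
\end{equation}
By Lemma \ref{lem:ideals}, $\ell_r=[1]+\dots+[r+1]$, and so $\ell_r=\nu_r+\ell_{r-2}$.

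The next lemma follows the curve $u=0$ along repeated isogenies.

\begin{lem}\label{lem:curves}
There are elements $\alpha_a\in A_1$ and Eisenstein polynomials $\varphi_a\in A$ of degree $\delta_a$, for $a\geq1$, such that
\[\alpha_1=u,\qquad\varphi_a=\bar\alpha_a\alpha_{a+1},\qquad\alpha_a=(\mathrm{unit})\,\bar e+(\mathrm{unit})\,e^{\delta_a-1}.\]
\end{lem}

\begin{proof}
The last condition says that $\alpha_a$ has order $1$ modulo $e$ and order $\delta_a-1$ modulo $\bar e$. This holds for $\alpha_1=u$. Given $\alpha_a$, the ring $A_1/\bar\alpha_a$ is a discrete valuation ring with residue field $\Fp$ and uniformizer $\bar e$. In it, $e$ has valuation $\delta_a-1$, so $p$ has valuation $\delta_a$ and $u$ is a uniformizer. The kernel of $A\to A_1/\bar\alpha_a$ is therefore generated by an Eisenstein polynomial $\varphi_a$ of degree $\delta_a$. Define $\alpha_{a+1}=\varphi_a/\bar\alpha_a$. Modulo $e$ it has order $\delta_a-(\delta_a-1)=1$, and modulo $\bar e$ it has order $p\delta_a-1=\delta_{a+1}-1$.
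\end{proof}

Put $\varphi_0=u$, and let $f_r=\varphi_{r-1}\varphi_{r-3}\cdots$ be the product of the $\varphi_a$ with $0\leq a<r$ and $a\equiv r-1$ modulo $2$. Thus $f_0=1$, and $f_r\equiv u^{[r]}$ modulo $p$. In $A_1$ we have
\begin{equation}\label{eq:factor}
f_r=\alpha_r\bar\alpha_{r-1}\alpha_{r-2}\bar\alpha_{r-3}\cdots,\qquad\text{and so}\qquad f_{r+1}=\alpha_{r+1}\bar f_r.
\end{equation}

\begin{prp}\label{prp:generators}
For $r\geq-1$, we have $I_r=(f_{r+1},f_{r+2})$.
\end{prp}

\begin{proof}
This is clear for $r=-1$ and $r=0$. Let $r\geq1$, assume $I_{r-1}=(f_r,f_{r+1})$, and let $g$ be $f_{r+1}$ or $f_{r+2}$. Then $g\in I_{r-1}$. We claim that $\bar g$ and $g^p$ both lie in $eI_{r-1}A_1+f_{r+1}A_1$.

The ideal $(e,f_{r+1})$ of $A_1$ consists of the elements of order at least $[r+1]$ modulo $e$. So it contains $\bar\alpha_{r+1}$ and $f_{r+2}$. The claim now follows from the formulas $\bar f_{r+1}=\bar\alpha_{r+1}f_r$ and $\bar f_{r+2}=\bar\alpha_{r+2}f_{r+1}$.

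The difference $\bar g-g^p$ is divisible by $e$, and $e$ is coprime to $f_{r+1}$. Hence $\bar g-g^p\in eI_{r-1}A_1$, and $g\in I_r$ by Lemma \ref{lem:ideals}.

It remains to compare colengths. For $a<b$, the ideal $(\varphi_a,\varphi_b)$ has colength $\delta_a$ in $A$. By additivity, $(f_{r+1},f_{r+2})$ has colength $\sum_{a\leq r}\delta_a(\lfloor\frac{r-a}2\rfloor+1)=\nu_r+\nu_{r-2}+\dots=\ell_r$.
\end{proof}

\begin{lem}\label{lem:members}
Let $r\geq0$.
\begin{enumerate}
\item The elements $e^{p\nu_r+1}$ and $\bar e^{\nu_r+1}$ lie in $I_rA_1$.
\item The element $\bar ee^{\delta_{r+1}-1}$ lies in $I_rA_1$.
\item If $r\geq1$ and $k\geq\nu_{r-1}+2$, then $\bar\pi\pi^k\in I_rA_1+\pi^{k+1}A_1$, both for $\pi=e$ and for $\pi=\bar e$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\gamma$ run over the prime factors of $f_{r+1}$ in \eqref{eq:factor}. Let $v_\gamma$ be the valuation of the discrete valuation ring $A_1/\gamma$, and put $g_\gamma=f_{r+2}f_{r+1}/\gamma$. We claim that an element $x$ lies in $I_rA_1$ if $v_\gamma(x)\geq v_\gamma(g_\gamma)$ for all $\gamma$. Indeed, choose $b_\gamma$ with $b_\gamma g_\gamma\equiv x$ modulo $\gamma$. Then $x-\sum b_\gamma g_\gamma$ is divisible by every $\gamma$, hence by $f_{r+1}$.

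The product $f_{r+1}f_{r+2}$ is that of $\alpha_1,\dots,\alpha_{r+2}$ and $\bar\alpha_1,\dots,\bar\alpha_{r+1}$. For $\gamma=\alpha_a$ we have $v_\gamma(\bar\alpha_b)=1$, and $v_\gamma(\alpha_b)=\min(\delta_a,\delta_b)-1$ for $b\neq a$. The conjugate formulas hold for $\gamma=\bar\alpha_a$. Therefore
\[v_{\alpha_a}(g_{\alpha_a})\leq\sum_{b=1}^{r+1}(\delta_b-1)+(r+1)=p\nu_r+1,\qquad v_{\bar\alpha_a}(g_{\bar\alpha_a})\leq\sum_{b=1}^r(\delta_b-1)+(r+2)=\nu_r+1.\]
Both $e$ and $\bar e$ have positive valuation for every $\gamma$, and $v_{\alpha_a}(\bar e)\geq p$. So both elements satisfy the criterion.

(2) Modulo $e^{\delta_{r+1}-1}$, the elements $\alpha_{r+1}$ and $\alpha_{r+2}$ are unit multiples of $\bar e$. By \eqref{eq:factor}, this gives
\begin{equation}\label{eq:step}
\bar e\cdot\overline{I_{r-1}A_1}\subset I_rA_1+e^{\delta_{r+1}-1}A_1.
\end{equation}
The ideal $\overline{I_{r-1}A_1}$ contains $e^{\nu_{r-1}+1}$. This follows from (1) if $r\geq1$, and is trivial if $r=0$. Hence
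\begin{equation}\label{eq:arm}
\bar ee^{\nu_{r-1}+1}\in I_rA_1+e^{\delta_{r+1}-1}A_1.
\end{equation}
Multiply by $e^{\delta_{r+1}-\nu_{r-1}-2}$. By \eqref{eq:nu}, the error term becomes a multiple of $e^{p\nu_r+1}$, so (2) follows from (1).

(3) For $\pi=e$ this follows from \eqref{eq:arm}. For $\pi=\bar e$, conjugate \eqref{eq:arm} for $r-1$ to get
\[e\bar e^{\nu_{r-2}+1}\in\overline{I_{r-1}A_1}+\bar e^{\delta_r-1}A_1.\]
Multiply by $\bar e$ and apply \eqref{eq:step}, then multiply by $\bar e$ again and apply (2). The result is
\[e\bar e^{\nu_{r-2}+3}\in I_rA_1+\bar e^{\delta_r+1}A_1.\]
This suffices, because $\nu_{r-2}+3\leq\nu_{r-1}+2\leq\delta_r$.
\end{proof}

\section{The calculation at height two}\label{section:two}

The two outer cohomology groups of $\cC_r(N)$ can be treated together. Let $A'\subset A_1$ be the $A$-submodule spanned by $1,e,\dots,e^{p-1}$, and let $(\pi,L,c)$ be one of the triples
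\[(e,A,p),\qquad(\bar e,A',1).\]
In both cases $A_1/L$ is free over $A$ of rank $c$, and the descriptions of $A_1/e$ and $A_1/\bar e$ show that
\[L+\pi A_1=A_1,\qquad L\cap\pi A_1=pL.\]
For $k\geq0$, define the $A$-module $M_k:=A_1/(L+\pi^{k+1}A_1)$. Note that $M_0=0$.

\begin{lem}\label{lem:modules}
Let $k\geq1$. Multiplication by $p$ gives an injection $M_{k-1}\to M_k$ whose cokernel has length $k$. The module $M_k/\fm M_k$ has length $\min(k,c)$, and $u^{2k}M_k=0$.
\end{lem}

\begin{proof}
Suppose $pb=l+\pi^{k+1}b'$ with $l\in L$. Then $l=pl'$ with $l'\in L$, so $\bar\pi(b-l')=\pi^kb'$, and $b-l'\in\pi^kA_1$. This proves injectivity.

Next, $A_1/(L+pA_1)\cong\pi A_1/pA_1\cong A_1/\bar\pi$. This is a discrete valuation ring with uniformizer $\pi$, in which $u$ has valuation $c$. Its quotient by $\pi^k$ is $M_k/pM_k$, which gives both lengths.

For the last claim, filter $A_1$ by giving $e$ degree $1$ and giving $\bar e$ degree $1$ in the first case, or $p+1$ in the second. The associated graded ring is $\Fp[e,\bar e]$. Up to a scalar, the leading form of $u$ is $\bar e$ in the first case and $e^p$ in the second. Consider the elements $p^au^j$ of $A$ in the first case, and the elements $p^au^je^l$ of $A'$, with $l<p$, in the second. Their leading forms include all the monomials $\pi^a\bar\pi^b$ with $b\geq a$.

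Every other monomial is either divisible by $\pi^{k+1}$ or divides $\pi^k\bar\pi^{k-1}$. In both cases $\pi^k\bar\pi^{k-1}$ has smaller degree than $u^{2k}$. By successive approximation, $u^{2k}A_1$ lies in the closed submodule $L+\pi^{k+1}A_1$.
\end{proof}

\begin{prp}\label{prp:lengths}
For all $r\in\mathbb{Z}$ and $k\geq0$, the module $M_k/I_rM_k$ has length $\Phi^c_r(k)$.
\end{prp}

\begin{proof}
Call this length $g_r(k)$. By Lemma \ref{lem:members}(1),
\begin{equation}\label{eq:saturate}
g_r(k)=c\,\ell_r\qquad\text{for }k\geq c\nu_r.
\end{equation}
The proposition is trivial for $r<0$ or $k=0$, and follows from Lemma \ref{lem:modules} for $r=0$. Let $r,k\geq1$. Since
\[\Phi^c_r(k)=\min(k,c\nu_r)+\Phi^c_{r-2}(k-1),\]
it suffices by induction on $r$ to prove that
\begin{equation}\label{eq:recursion}
g_r(k)=\min(k,c\nu_r)+g_{r-2}(k-1).
\end{equation}
Put $k_0=\delta_r/2$. By \eqref{eq:nu}, we have $p\nu_{r-2}<\nu_{r-1}<k_0\leq\nu_r$.

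Suppose first that $k\leq k_0$. Then $u^{\delta_r}$ kills $M_k$. Modulo $u^{\delta_r}$, the Eisenstein polynomials $\varphi_r$ and $\varphi_{r+1}$ are unit multiples of $p$. Proposition \ref{prp:generators} gives $I_r=(\varphi_rf_{r-1},\varphi_{r+1}f_r)$, and so $I_rM_k=pI_{r-2}M_k$. Lemma \ref{lem:modules} now yields $g_r(k)=k+g_{r-2}(k-1)$, which is \eqref{eq:recursion}.

For $k\geq k_0$, we have $g_{r-2}(k-1)=c\,\ell_{r-2}$ by \eqref{eq:saturate}. In particular, using $\ell_r=\nu_r+\ell_{r-2}$,
\[g_r(k_0)=k_0+c\,\ell_{r-2},\qquad g_r(k)=c\nu_r+c\,\ell_{r-2}\quad\text{for }k\geq c\nu_r.\]
For $k>k_0$, the kernel of the surjection $M_k/I_rM_k\to M_{k-1}/I_rM_{k-1}$ is a quotient of
\[(\pi^kA_1+I_rA_1)/(\pi^{k+1}A_1+I_rA_1).\]
This cyclic $A_1$-module is killed by $\pi$, and by $\bar\pi$ according to Lemma \ref{lem:members}(3), so it has length at most one. Thus $g_r$ increases by at most one at each step beyond $k_0$. The two values above force it to increase by exactly one at each step from $k_0$ to $c\nu_r$. This proves \eqref{eq:recursion} for $k\geq k_0$.
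\end{proof}

\begin{prp}\label{prp:cohomology}
For $r\geq0$ and $N\geq1$, the groups $H^0$, $H^1$ and $H^2$ of $\cC_r(N)$ have lengths
\[\Phi^1_r(N+1),\qquad\Phi^1_r(N+1)+\Phi^p_{r-2}(N-1)-1,\qquad\Phi^p_{r-2}(N-1).\]
\end{prp}

\begin{proof}
By Lemma \ref{lem:shape}, $H^2=A_1/(A+e^NA_1+I_{r-2}A_1)$. This is $M_{N-1}/I_{r-2}M_{N-1}$ for the triple $(e,A,p)$, so Proposition \ref{prp:lengths} gives its length.

The group $H^0$ consists of those $g\in A/I_r$ with $e^N\bar g\in(f_r,f_{r+1})A_1$, or equivalently with $\bar e^Ng\in(\bar f_r,\bar f_{r+1})$. Recall that $f_{r+1}=\alpha_{r+1}\bar f_r$ and $f_{r+2}=\alpha_{r+2}\bar f_{r+1}$ are coprime. By unique factorization, the condition is equivalent to
\[\alpha_{r+1}\alpha_{r+2}\,\bar e^Ng\in I_rA_1.\]
By Lemma \ref{lem:curves} and Lemma \ref{lem:members}(1),(2), the product $\alpha_{r+1}\alpha_{r+2}$ is a unit multiple of $\bar e^2$ modulo $I_rA_1$. So the condition is $\bar e^{N+2}g\in I_rA_1$.

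Let $\tau:A_1\to A$ extract the coefficient of $e^p$. Its kernel is $A'$. The pairing $(b,b')\mapsto\tau(bb')$ is perfect, because $A_1$ is obtained from $A$ by adjoining a root $e$ of a monic polynomial. Hence $H^0$ is the annihilator in $A/I_r$ of the ideal $J=\tau(\bar e^{N+2}A_1)$. The ring $A/I_r$ is an Artinian complete intersection, hence Gorenstein, so this annihilator has the same length as $A/(I_r+J)$. The latter is $M_{N+1}/I_rM_{N+1}$ for the triple $(\bar e,A',1)$, and has length $\Phi^1_r(N+1)$.

Finally, the Euler characteristic of $\cC_r(N)$ is
\[\ell_r-(p+1)\ell_{r-1}+p\,\ell_{r-2}=[r+1]-p[r]=1,\]
which determines the length of $H^1$.
\end{proof}

\begin{thm}[Height two]\label{thm:two}
Let $p$ be odd, $h=2$ and $n\geq1$. Then
\[P_n(z)=Q_n(z)\prod_{r=1}^{n}\left(\frac{1+\varepsilon z^{p^r}}{1-z^{p^r}}\right)^{\lambda_r-\lambda_{r-1}},\qquad\text{where}\quad\lambda_r=\Phi^1_r\big(\lfloor\tfrac n2\rfloor+1\big)+\Phi^p_{r-2}\big(\lfloor\tfrac{n-1}2\rfloor\big).\]
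\end{thm}

\begin{proof}
Let $n\geq3$, so that Theorem \ref{thm:general} applies. If $n$ is odd, then $d_r$ is the sum of the lengths of $H^0(\cC_r(\frac{n-1}2))$ and $H^2(\cC_r(\frac{n+1}2))$, which is $\lambda_r$ by Proposition \ref{prp:cohomology}. If $n$ is even, then $d_r$ is the length of $H^1(\cC_r(\frac n2))$, which is $\lambda_r-1$. In both cases $d_r-d_{r-1}=\lambda_r-\lambda_{r-1}$.

Since $\nu_a\geq a+1$ for $a\geq0$, we have $\Phi^c_r(k)=\binom{k+1}2$ whenever $r\geq2k-2$. Hence $\lambda_r$ is constant for $r\geq n$, and the product is finite.

For $n=1$ the formula reads $P_1(z)=(1-z)^{-1}$, which holds because each $D_{1,w}(S^q)$ is an even sphere. For $n=2$ it gives the exponents $(1,1)$. This agrees with Yamaguchi's theorem \cite{Yamaguchi} that, additively, the Morava $K$-theory of $\Omega^2S^{2m+1}$ at height $h$ is
\[\Lambda(x_0,\dots,x_h)\otimes\Fp[y_1,y_2,\dots]/(y_1^{p^h},y_2^{p^h},\dots),\]
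with $x_a$ odd, $y_a$ even, and both of weight $p^a$.
\end{proof}

Together with Proposition \ref{prp:even}, this determines the ranks of the height two Morava $K$-theory of $D_{n,w}(S^q)$ for all $n$, $w$ and $q$. In particular, the unordered configuration spaces of $\mathbb{R}^n$ have Poincar\'e series $P_n(z)$ for $n$ odd, and $P_{n-1}(z)P_n(z^2)$ for $n$ even.

\end{document}
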